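\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\hN}{\widehat{\mathcal N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Uniform simplicial models for negatively curved orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finite-volume hyperbolic orbifold of dimension $n\neq3$ is homotopy equivalent to a simplicial complex of bounded degree whose size is linear in the volume. The constants depend on $n$ alone, and neither on the orders of finite subgroups nor on the lengths of closed geodesics. An analogous statement holds in pinched negative curvature, and in dimension $3$ after adding a necessary logarithmic term for each short geodesic.

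As consequences, we bound the torsion homology of these orbifolds and, for $n\geq4$, of their fundamental groups, and we settle the non-arithmetic cases of Gelander's conjecture on homotopy type and volume.
\end{abstract}
\maketitle

\section{Introduction}

In negative curvature, a space of small volume cannot have complicated homology. For an $n$-dimensional Hadamard manifold $X$ with curvature in $[-1,0)$ and a torsion-free lattice $\Gamma<\Isom(X)$, Gromov \cite{BGS} proved
\[
b_k(X/\Gamma;\mathbb K)\leq C(n)\cdot\Vol(X/\Gamma)
\]
for every field $\mathbb K$. Samet \cite{Samet} treated lattices with torsion in characteristic $0$. Kapon and Slutsky \cite{KS} recently obtained the same inequality for all lattices and all fields.

Less is known about torsion in homology and about the homotopy type. A \emph{$(D,V)$-simplicial complex} has at most $V$ vertices, each of degree at most $D$. Gelander \cite[Conjecture 1.3]{Gel} conjectured that an irreducible finite-volume manifold modelled on a symmetric space of non-compact type, assumed arithmetic if its dimension is $3$, is homotopy equivalent to a $(D,C\cdot\Vol)$-simplicial complex, with $C$ and $D$ depending only on the symmetric space. He proved this for non-compact arithmetic manifolds. Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR} proved it for compact arithmetic ones. For general negatively curved manifolds, Bader, Gelander and Sauer \cite{BaGS} found such a model for the complement of the cusps and tubes. It gives
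\[
\log|\tors H_k(X/\Gamma;\Z)|\leq C(n)\cdot\Vol(X/\Gamma)\qquad(n\neq3),
\]
and they ask whether the corresponding bound for rank one lattices survives in the presence of torsion.

The closest result to ours is due to Senska \cite{Sen}, who constructed a simplicial model for hyperbolic orbifolds and deduced a torsion bound. His constants depend on an upper bound $\eta$ for the orders of finite subgroups of $\Gamma$ and on a lower bound $\nu$ for the translation lengths of hyperbolic elements. He expected that $\nu$ could be removed, but not $\eta$. We remove both.

Throughout, $X$ is an $n$-dimensional Hadamard manifold with sectional curvature in $[-1,-a^2]$, where $0<a\leq1$, and $\Gamma<\Isom(X)$ is any lattice. We regard $M=X/\Gamma$ as a topological space. Cutting off the cusps gives a compact deformation retract $M_+$; as in \cite{Sen}, the tubes remain in $M_+$. Put
\[
\V(M)=\Vol(M)\quad(n\neq3),\qquad \V(M)=\Vol(M)+\sum_\alpha\log\frac1{\ell(\alpha)}\quad(n=3).
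\]
The sum runs over the core geodesics of the tubes and $\ell(\alpha)$ is the least translation length along $\alpha$; see Section \ref{sec:thick}.

\begin{thmA}[see Theorem \ref{thm:main}]
There are constants $C=C(n,a)$ and $D=D(n,a)$ such that $(M_+,\partial M_+)$ is homotopy equivalent to a $(D,C\cdot\V(M))$-simplicial pair.
\end{thmA}

For hyperbolic orbifolds the constants thus depend on $n$ only. In dimension $3$ we have $\V(M)\leq C\log(2+1/\nu)\Vol(M)$, so there too $\eta$ disappears. Even for manifolds the theorem has a new consequence: together with \cite{Gel,FHR}, it proves Gelander's conjecture as originally stated (Corollary \ref{cor:gel}). For homology we obtain the following.

\begin{thmA}[see Theorem \ref{thm:tors}]
There is $C=C(n,a)$ such that, for all $k$,
\[
\log|\tors H_k(M;\Z)|\leq C\cdot\V(M).
\]
\end{thmA}

When $\Gamma$ has torsion, its homology differs from that of $M$. The next result answers the question of \cite{BaGS} in each fixed degree.

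\begin{thmA}[see Theorem \ref{thm:group}]
For $n\geq4$ and every $k$ there is $C=C(n,a,k)$ such that
\[
\log|\tors H_k(\Gamma;\Z)|\leq C\cdot\Vol(M).
\]
\end{thmA}

These statements have the best possible form. In every dimension there are hyperbolic manifolds of arbitrarily large volume whose first Betti number is proportional to the volume \cite{Lub}. The $(p,1)$-fillings of the figure-eight knot complement have bounded volume, $H_1=\Z/p$, and systole of order $p^{-2}$ \cite{NZ}. So the extra term for $n=3$ is needed and has the right order. The last theorem fails for $n=3$ by the same examples, and for $n=2$ by the $(p,p,p)$ triangle groups. Its constant must depend on $k$, because right-angled reflection groups retract onto $(\Z/2)^2$.

We do not know whether the dependence on $a$ can be removed from the first two theorems, as it can for Betti numbers and for the torsion homology of manifolds. Nor do we obtain triangulations of $M$, only homotopy models.

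The proof covers $X$ by small balls and merges those that differ by a short elliptic element of small rotation. The resulting cover is not good, but strict convexity shows that its nerve still has the correct equivariant homotopy type. The tubes are then rebuilt from their boundaries, using that these have polynomial growth. The use of commuting short elements and their minimal sets goes back to \cite{BGS,Samet}, and the retraction of nerves adapts Rips's contraction argument for hyperbolic groups. Estimating a thin part by expanding it outwards also appears, by different means, in \cite{FHR}. The rebuilding is in the spirit of \cite{ABFG}.

\subsection{Structure of the paper}
Section \ref{sec:prelim} collects standard tools. Section \ref{sec:thick} describes the thin part and bounds the number of small balls needed to cover $M_+$. The simplicial model is built in Section \ref{sec:model}, and Section \ref{sec:app} contains the applications.

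\section{Preliminaries}\label{sec:prelim}

We assume $n\geq3$ until Theorem \ref{thm:main}. The letter $C$ denotes constants depending only on $n$, $a$ and any displayed parameters, and \emph{bounded} means bounded by such a constant. We write $d_\gamma(x)=d(x,\gamma x)$, $\Min(\gamma)$ for the set where $d_\gamma$ is minimal, and $\Gamma_Y$ for the stabilizer of $Y$. By volume comparison, an $R$-ball is covered by $C(t)e^{nR}$ sets of diameter $<t$. For $R\leq1$, the size of a $t$-separated subset of an $R$-ball is bounded in terms of $R/t$.

Let $Y\subsetneq X$ be a complete totally geodesic submanifold, possibly a point, and call $h=d(\cdot,Y)$ the \emph{height}. Let $b$ be a Busemann function and $\mathbf g$ the metric tensor. Hessian comparison gives
\begin{equation}\label{eq:hess}
\begin{gathered}
a\tanh(ah)(\mathbf g-dh^2)\leq\Hess h\leq\coth(h)(\mathbf g-dh^2),\\
a(\mathbf g-db^2)\leq\Hess b\leq\mathbf g.
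\end{gathered}
\end{equation}
Integrating along geodesics normal to $Y$ yields the following facts about maps which commute with all isometries preserving $Y$.
\begin{itemize}
\item[(R1)] The projection onto the convex set $\{h\leq t\}$ multiplies lengths of vectors at height $t+T$ by at most $2e^{-aT}$. Hence it multiplies distances $\leq1$ between points of height $t+T$ by at most $Ce^{-aT}$.
\item[(R2)] Moving every point towards $Y$ by $T$ (stopping at $Y$) is $1$-Lipschitz, and so is dividing its height by $T\geq1$. The inverse maps are locally $C(T)$-Lipschitz on $\{h\geq\frac12\}$ and on $\{h\leq2\}$, respectively.
\end{itemize}

By the Margulis lemma \cite{BGS} there are $\mu\in(0,1]$ and $m\in\mathbb N$, depending on $n$, such that $\Gamma(x)=\langle\gamma\in\Gamma:d_\gamma(x)<\mu\rangle$ has a nilpotent normal subgroup of index at most $m$. We use the following facts from \cite{Bow}; see also \cite[Section 3]{Sen}. Each $\Gamma(x)$ is finite, \emph{axial} (infinite and preserving a geodesic), or \emph{parabolic} (infinite and contained in $\Gamma_z$ for a parabolic fixed point $z$). The group $\Gamma_z$ contains no hyperbolic element and acts cocompactly on each horosphere around $z$. For $t>0$, the set of points that every parabolic element moves by at least $t$ is cocompact.

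A finite or axial group preserves a point or a geodesic. Its action on the parallel vector fields along this set is a homomorphism $\rot$ to $O(n)$. The operator norm $|\gamma|=\|\rot(\gamma)-1\|$ depends only on the elliptic or hyperbolic isometry $\gamma$. By compactness of $O(n)$ there is a bounded $m_1>m$ such that among any $m_1$ elements of a finite or axial group there are two with $|g^{-1}g'|<\frac1{2m}$.

\begin{lem}\label{lem:elem}
\begin{enumerate}
\item In a finite or axial subgroup of $\Gamma$, elements with $|\gamma|<\frac12$ commute with each other.
\item For a parabolic fixed point $z$, the group $\Gamma_z$ has a torsion-free subgroup of index at most $m$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This is Frobenius's argument. Let $A$ and $B_0$ be the rotations of two such elements, and put $B_{i+1}=[A,B_i]$. The elements do not reverse the axis, so the $B_i$ with $i\geq1$ lie in the image of its finite pointwise stabilizer. Since $\|B_{i+1}-1\|\leq2\|A-1\|\,\|B_i-1\|$, some $B_i$ is trivial. If $B_{i+2}=1$, then $A$ commutes with $B_iAB_i^{-1}$. As $B_i$ sends no nonzero complex vector to an orthogonal one, it preserves the eigenspaces of $A$, so $B_{i+1}=1$. Thus $B_1=1$. The commutator of the two elements therefore fixes a point and has trivial differential there.

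(2) The group $\Gamma_z$ is finitely generated, so it equals $\Gamma(x)$ for $x$ near $z$. The torsion subgroup of its nilpotent normal subgroup is finite and normal in $\Gamma_z$; let $Y$ be its fixed set. By cocompactness, $d(\cdot,Y)$ is bounded on a given horosphere. But $Y$ contains points at arbitrary depth $t$ inside the horoball. If $Y\neq X$, a normal ray from such a point meets the horosphere at distance at least $t$ from $Y$. Hence $Y=X$.
\end{proof}

For $\Lambda\leq\Gamma$, a \emph{model} for $\Lambda$ is a $\Lambda$-complex with finite stabilizers in which every finite subgroup has contractible fixed set. The space $X$ is a model. Any $\Lambda$-complex with finite stabilizers maps to any model, uniquely up to $\Lambda$-homotopy. A map between such complexes is a $\Lambda$-homotopy equivalence if it is a homotopy equivalence on all fixed sets \cite{Lueck}. Quotients of simplicial complexes are always formed after two barycentric subdivisions, so they are again simplicial \cite[III.1]{Bre}.

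\begin{lem}\label{lem:nerve}
\begin{enumerate}
\item Let $\Lambda$ permute a locally finite family of open convex subsets of $X$, with finite stabilizers on the index set. If their union is $\Lambda$-homotopy equivalent to $X$, then their nerve is a model.
\item Let $f:\bigcup K_i\to\bigcup K_i'$ be a $\Lambda$-map of complexes with finite stabilizers, where $\Lambda$ permutes the indices of the subcomplexes and $f(K_i)\subseteq K_i'$. Suppose that for every finite nonempty $J$, the map $\bigcap_JK_i\to\bigcap_JK_i'$ is a $\Lambda_J$-homotopy equivalence. Then $f$ is a $\Lambda$-homotopy equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H\leq\Lambda$ be finite. The $H$-fixed set of a union is covered by the fixed sets of the intersections over the $H$-orbits of indices. In (1) these are convex, and their nerve is the $H$-fixed set of the original nerve, because a nonempty $H$-invariant convex set contains a fixed point. Now apply the ordinary nerve and gluing lemmas.
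\end{proof}

\section{Thick-thin decomposition}\label{sec:thick}

Put $\eps=\mu/10$. Let $\Theta$ be the set of nontrivial elliptic or hyperbolic $\gamma\in\Gamma$ with $|\gamma|<\frac1{2m}$ and $\min d_\gamma<\eps$, and let
\[
\Theta_t(x)=\{\gamma\in\Theta:d_\gamma(x)<t\}.
\]
A \emph{stratum} is a nonempty set $Y(F)=\bigcap_{\gamma\in F}\Min(\gamma)$ with $F\subseteq\Theta$. This includes $X=Y(\emptyset)$.

\begin{lem}\label{lem:strata}
Let $x\in X$.
\begin{enumerate}
\item The elements of $\Theta_\mu(x)$ commute. If there is one, $\Gamma(x)$ is not parabolic.
\item For $F\subseteq\Theta_\mu(x)$, the set $Y(F)$ is a stratum invariant under $\Theta_\mu(x)$. It is complete, totally geodesic, and of codimension $\geq2$ if $F\neq\emptyset$. At most $2^n+1$ strata arise in this way, and they include all strata meeting $B(x,\mu/4)$.
\item Suppose that no parabolic element moves $x$ by less than $t\leq\eps$. Then the elements with $d_\gamma(x)\leq1$ lie in at most $C(t)$ left cosets of $\langle\Theta_t(x)\rangle$.
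\end{enumerate}
\end{lem}

\begin{proof}
A nontrivial element of order at most $m$ has $|\gamma|\geq4/m$. So (1) follows from Lemma \ref{lem:elem}.

In (2), the elliptic elements of $\Theta_\mu(x)$ have a common fixed point, and they fix the axis pointwise if $\Gamma(x)$ is axial. Hence $Y(F)$ is that axis or the exponential of a sum of isotypic components of an abelian subgroup of $SO(n)$. If $Y(F)$ meets $B(x,\mu/4)$, then $d_\gamma(x)<\eps+\mu/2$ for $\gamma\in F$.

For (3), cover $\overline B(x,1)$ by $C(t)$ sets of diameter $<t$. Suppose $m_1$ elements move $x$ into the same set. Then some quotient $g^{-1}g'$ of two of them has $|g^{-1}g'|<\frac1{2m}$, or is parabolic by Lemma \ref{lem:elem}(2). The latter is excluded, so the quotient lies in $\Theta_t(x)$.
\end{proof}

For a parabolic fixed point $z$, let $\phi_z$ be the minimum of the $d_g$ over parabolic $g\in\Gamma_z$. Along each geodesic coming from $z$ it increases strictly from $0$ to $\infty$. Set
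\[
\Omega_z=\{\phi_z<2\eps\},\qquad X_+=X\setminus\bigcup_z\Omega_z,\qquad X_0=\bigcap_z\{\phi_z\geq\eps\},
\]
and $M_+=X_+/\Gamma$, $M_0=X_0/\Gamma$. Both quotients are compact. Flowing along these geodesics retracts $M$ onto $M_+$ and provides a collar for $\partial M_+=\bigcup_z\partial\Omega_z/\Gamma$. All strata other than $X$ lie in $X_0$, so there are finitely many up to $\Gamma$.

If $\alpha$ is the axis of a hyperbolic element of $\Theta$, let $\phi_\alpha$ be the minimum of the $d_g$ over hyperbolic $g\in\Theta\cap\Gamma_\alpha$. Let $\ell(\alpha)$ be the least positive translation length in $\Gamma_\alpha$. The sets $\{\phi_z<\mu\}$ and $\{\phi_\alpha<\mu\}$ are pairwise disjoint. We call $\alpha$ \emph{short} if $\min\phi_\alpha<\eps/4$, and then $\{\phi_\alpha<\eps\}$ is its \emph{tube}. The sum defining $\V=\V(M)$ runs over the $\Gamma$-orbits of short axes.

\begin{lem}\label{lem:dir}
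There is $c_1=c_1(n,a)>0$ with the following property. If $g\in\Gamma$ is hyperbolic and $d_g(x)\leq c_1e^{-nd(x,y)}$, then some power of $g$ lies in $\Theta_{\eps/4}(y)$.
\end{lem}

\begin{proof}
The points $g^jy$ with $0\leq j\leq1/d_g(x)$ lie within $d(x,y)+1$ of $x$. For small $c_1$, some $m_1$ of them lie in a set of diameter $<\eps/4$. Two of the corresponding powers have the required quotient.
\end{proof}

Let $N(x)=\#\{\gamma\in\Gamma:d_\gamma(x)\leq1\}$. Define the weight $\omega=1+\log N$ if $n\geq4$, and $\omega=1$ if $n=3$. A covering argument as above gives $N(y)\geq N(x)/C(R)$ whenever $d(x,y)\leq R$. Hence $|\omega(x)-\omega(y)|\leq C(R)$.

\begin{thm}\label{thm:count}
Every $t$-separated set $E\subseteq M_0$ satisfies $\sum_{x\in E}\omega(x)\leq C(t)\V$.
\end{thm}

\begin{proof}
We choose a large integer $L$, then a small $\tau>0$, then a large $N_0$, all depending only on $n$ and $a$. By passing to nearest points, it suffices to treat a maximal $\tau$-separated set $E\subseteq M_0$. We fix a lift to $X$ of each of its points. The points with $N(x)\leq N_0$ are centres of disjoint balls of volume at least $1/C$, so they contribute at most $C\Vol(M)$.

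For any other $x\in E$, Lemma \ref{lem:strata}(3) provides $\gamma\in\Theta_\tau(x)$. Let $Y=\Min(\gamma)$, $h=d(\cdot,Y)$ and $\Lambda=\Gamma_Y$. The level set $\Sigma=\{h=h(x)\}$ is connected. Call $x$ \emph{exceptional} if $h(x)>1$ and $\Sigma\subseteq B(\Lambda x,\tau)$, and \emph{regular} otherwise.

\emph{Regular points.} We assign to $x$ points $x_1,\dots,x_L$ within $\tau$ of $x$, and push them outwards to \emph{children} $y_1,\dots,y_L$.

If $h(x)\leq1$, let $x_i$ lie at height $h(x)+i\tau/L$ on a normal ray through $x$. Obtain $y_i$ by multiplying the height by $2L$.

If $h(x)>1$, the function $d(\cdot,\Lambda x)$ takes all values in $[0,\tau]$ on $\Sigma$. So there are $x_i\in\Sigma$ with $d(x_i,x)=d(x_i,\Lambda x)=i\tau/L$. Obtain $y_i$ by moving $x_i$ outwards by $T=a^{-1}\log(CL)$.

In both cases the children are $2\tau$-separated in $X/\Lambda$: in the first by their heights, in the second by (R1). They lie within $C(L)$ of $x$, so for large $N_0$ we have $\omega\geq\omega(x)/2$ on their $\tau$-neighbourhoods. By (R2), $d_\gamma(y_i)\leq C(L)\tau<\mu/2$. In particular $y_i\in X_0$, so $y_i$ has a translate within $\tau$ of a point of $E$.

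Fix $y\in E$ and suppose that $d(gy_i,y)<\tau$ with $g\in\Gamma$. Then $g\gamma g^{-1}\in\Theta_\mu(y)$, so $gY$ is one of at most $2^n+1$ strata. The point $gx$ lies within $2\tau$ of the image of $y$ under one of the two $1$-Lipschitz maps of (R2) for this stratum. Since $E$ is $\tau$-separated, the number of possible $x$ is bounded independently of $L$ and $\tau$. Finally, $x$ and $gY$ determine $g\Lambda$, and hence $i$. Thus $y$ serves at most $C_0$ children, with $C_0$ independent of $L$ and $\tau$. Taking $L\geq4C_0$ gives
\[
\sum_{x\text{ regular}}\omega(x)\leq\frac{2C_0}{L}\sum_{y\in E}\omega(y)\leq\frac12\sum_{y\in E}\omega(y).
\]

\emph{Exceptional points.} Let $\Lambda'=\langle g\in\Lambda:d_g(x)<2\tau\rangle$, a finite or axial group. By connectedness, $\Sigma\subseteq B(\Lambda'x,\tau)$. By Lemma \ref{lem:elem}(1), $\Lambda'$ has an abelian subgroup $H$ of index at most $m_1$. The connected set $\Sigma/H$ is covered by $m_1$ balls of radius $\tau$, so its diameter is less than $\frac12$.

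The group $\Lambda'$ preserves a point (if finite) or a geodesic (if axial) inside $Y$. This set must be all of $Y$. Otherwise the distance from it, composed with the projection to $Y$, would be an unbounded invariant Lipschitz function on $\Sigma$.

Suppose that $\codim Y\geq3$. The abelian group $\rot(H)$ then preserves a nontrivial orthogonal splitting of the parallel normal fields along $Y$. The two summands define $H$-invariant subsets of $\Sigma$. Take a point of each, project both to height $1$, and let $d$ be the distance of the projections. Their foot points are at most $d$ apart. Transporting one point to the foot point of the other moves it by at most $d\cosh1$, and endpoints of orthogonal unit geodesics are at least $\sqrt2$ apart. So $d\geq\sqrt2/(1+\cosh1)>\frac12$, a contradiction.

Hence $n=3$ and $\Lambda'$ is axial with axis $Y$. One of its generators, or a product of two, is a hyperbolic $g$ with $d_g(x)<4\tau$. By Lemma \ref{lem:dir}, $Y$ is short. By (R1), $\ell(Y)\leq Ce^{-ah(x)}$. So, modulo $\Lambda$, the point $x$ lies within $\tau$ of a fixed normal segment of length $C\log(1/\ell(Y))$. Altogether there are at most $C\V$ exceptional points, each of weight $1$.
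\end{proof}

\begin{cor}\label{cor:short}
The sum of $\log(1/\ell(\alpha))$ over the orbits of short axes is at most $C\V$, and there are at most $C\Vol(M)$ such orbits.
\end{cor}

\begin{proof}
For $n\geq4$, choose a point on each axis. These points are $\eps$-separated in $M_0$ and have $N\geq1/\ell(\alpha)$, so Theorem \ref{thm:count} applies.

For $n=3$ only the second claim needs proof. Here all elements of $\Theta_\mu(x)$ have the same minimal set, a geodesic. Move away from $\alpha$ to the first point $x$ with $\Theta_\eps(x)=\emptyset$. These points are $\eps$-separated for inequivalent axes, and $N(x)$ is bounded by Lemma \ref{lem:strata}.
\end{proof}

\section{Efficient simplicial model}\label{sec:model}

We first quantify the contraction of the flow towards a stratum and prepare some combinatorial tools. Then we construct the cover, identify its nerve, and replace the parts of the nerve that lie in tubes.

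\subsection{The flow}
Fix $r=\frac1{50}\tanh(a\eps/2)\leq\eps/100$ and $\kappa=r/(8n)$.

\begin{lem}\label{lem:flow}
There are $0<\delta<s\leq\kappa/2$ with $\delta\leq r^3$, depending only on $n$ and $a$, with the following properties. Let $h$ be the height over a stratum $Y\neq X$, let $h(v)\geq\kappa$, and obtain $v'$ by moving $v$ towards $Y$ by $s$.
\begin{enumerate}
\item If $h(x)\leq h(v)$, then $d(x,v')\leq\max\{r/2,\ d(x,v)-3\delta\}$.
\item If $\gamma Y=Y$, then $d_\gamma(v')\leq\max\{r/2,\ d_\gamma(v)-3\delta\}$.
\end{enumerate}
Moreover, along geodesics coming from a parabolic fixed point $z$, the function $\phi_z$ grows at rate at least $100r$ wherever $\phi_z\geq\eps$.
\end{lem}

\begin{proof}
By \eqref{eq:hess}, $u=\sinh(ah)$ satisfies $u''\geq a^2u$ along geodesics. Let $[w,x]$ have length $l$ and make the angle $\beta$ at $w$ with the direction towards $Y$. Then
\[
u(x)\geq u(w)\cosh(al)-\cosh(ah(w))\cos\beta\,\sinh(al).
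\]
Suppose $h(w)\geq\kappa/2$, $l\geq r/8$ and $h(x)\leq h(w)+s$. For small $s$ we then have $u(x)\leq\frac12u(w)(1+\cosh(al))$, and therefore
\[
\cos\beta\geq c_0:=\tfrac12\tanh(a\kappa/2)\tanh(ar/16).
\]
Take $\delta\leq c_0s/3$. Claim (1) is trivial if $d(x,v)\leq r/4$, and otherwise follows from the first variation formula along $[v,v']$. Claim (2) follows from monotonicity if $d_\gamma(v)\leq r/2$, and otherwise from the same formula at both ends of $[w,\gamma w]$. For a cusp, use $u=e^{ab}$ and two points on the same horosphere. This gives $\cos\beta\geq\tanh(al/2)$.
\end{proof}

\subsection{Cones and cylinders}
In this subsection a \emph{complex} is a finite $\Delta$-complex with ordered simplices, and constants depend only on the parameters of the statement at hand. Let $|K|$ be the number of simplices of $K$, let $n_\sigma$ be the number of simplices having $\sigma$ as a face, and put
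\[
\|K\|_\theta=\sum_{v\text{ vertex}}n_v^{1+\theta}.
\]

We use Freudenthal's \emph{edgewise subdivision}. It cuts $[x_0,\dots,x_k]$ into $2^k$ ordered simplices with vertices $(x_i+x_j)/2$, compatibly with faces. The \emph{gaps} $x_i-x_{i-1}$ of each small $k$-simplex are the halves of the original gaps, in some order. A \emph{prism} on $K$ is $K\times[0,1]$ with $K$ at the bottom and its subdivision at the top, triangulated by coning off the boundary of each $\sigma\times[0,1]$ in order of dimension.

The next lemma is a local form of a result of Berdnikov \cite{Ber}, who achieves polylogarithmic loss. We prove the weaker estimate that we need by a random embedding, following the idea of Gromov and Guth \cite{GG}.

\begin{lem}\label{lem:degree}
Given $d$ and $\theta>0$, there are $C$ and $D$ such that every pair of complexes $(K,K')$ with $\dim K\leq d$ is homotopy equivalent to a $(D,C\|K\|_\theta)$-simplicial pair.
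\end{lem}

\begin{proof}
\emph{Step 1.} We show that a simplicial complex $L$ with $N$ vertices and degree at most $D_0$ is a full subcomplex of a contractible $(D_1,CN^{1+\vartheta})$-simplicial complex. Here $\vartheta>0$ is arbitrary, and $D_1$ and $C$ depend on $D_0$ and $\vartheta$.

Colour the vertices properly with $D_0+1$ colours. Take $k>D_0+1$ with $k/(k-D_0-1)\leq1+\vartheta$. Let $\lambda$ be the least power of $2$ with $\lambda^{k-D_0-1}\geq C'N$, where $C'$ is large. Place the vertices of colour $i$ independently and uniformly in the cube $\lambda(e_i+[0,\frac1{10k}]^k)\subset\mathbb R^k$, and extend affinely. Each simplex is embedded with scale $\lambda$ and bounded distortion.

Let $L'$ be the result of $\log_2\lambda$ edgewise subdivisions. Each vertex of $L'$ has a barycentric coordinate $\geq1/(D_0+1)$, so it lands in a given unit cube with probability at most $C\lambda^{-k}$. The probability that this cube receives vertices of $L'$ from $k+1$ pairwise disjoint simplices of $L$ is therefore at most $(CN\lambda^{D_0-k})^{k+1}$. Only $(2\lambda)^k$ cubes matter, so for large $C'$ there is a placement in which this never happens. Then every unit cube receives boundedly many vertices.

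Rounding now maps the vertices of $L'$ to $\{0,\dots,2\lambda\}^k$ with bounded fibres, and maps simplices to sets of $\ell^\infty$-diameter at most some constant $R\geq1$. The complex of all such sets is the nerve of a family of cubes whose union is a cube, so it is contractible. Attach the simplicial mapping cylinder of the rounding map to the stack of prisms leading from $L$ to $L'$. The result has bounded degree and size at most $C(N\lambda^{D_0}+\lambda^k)\leq CN^{1+\vartheta}$.

\emph{Step 2.} Barycentric subdivision increases $\|K\|_\theta$ by a bounded factor, because $\sum_{\sigma\ni v}n_\sigma\leq Cn_v$. So we may assume that $K$ is simplicial and $K'$ is full. Define contractible complexes $S_\sigma$ by descending induction on $\dim\sigma$. For maximal $\sigma$ take a point. Otherwise apply Step 1 to $\bigcup_{\tau\supsetneq\sigma}S_\tau$, using new vertices.

Each $S_\tau$ lies in at most $2^{d+1}$ of the $S_\sigma$, and there are at most $d$ rounds, so degrees stay bounded. Since $\sum_{\tau\supsetneq\sigma}n_\tau\leq2^{d+1}n_\sigma$, induction gives $|S_\sigma|\leq Cn_\sigma^{1+\theta}$ if $(1+\vartheta)^d\leq1+\theta$.

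The $S_\sigma$ intersect in the same pattern as the dual cones of $K$. A map sending each dual cone to the corresponding $S_\sigma$ is thus a homotopy equivalence $K\to\bigcup_vS_v$. It restricts to an equivalence from the derived neighbourhood of $K'$ to $\bigcup_{v\in K'}S_v$.
\end{proof}

A $\Z^l$-valued $1$-cocycle $\lambda$ on a complex determines a map to the torus $T^l$. Its mapping cylinder can be built at a cost logarithmic in the values of $\lambda$. We fix a triangulation of each torus, and write $|\lambda|$ for the largest absolute value of a coordinate of a value of $\lambda$.

\begin{lem}\label{lem:torus}
Let $d,l,b$ be given with $b\geq1$. To every complex $B$ of dimension at most $d$ with a $\Z^l$-valued cocycle $\lambda$ satisfying $|\lambda|\leq2^b$, one can assign a complex $Z(B)\supseteq B\sqcup T^l$ as follows, with $C=C(d,l)$.
\begin{enumerate}
\item $Z(B)$ deformation retracts to $T^l$, and $\lambda$ extends to a cocycle on $Z(B)$ of size at most $C(1+|\lambda|)$ that represents the standard class on $T^l$.
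\item $|Z(B)|\leq Cb(|B|+1)$ and $\dim Z(B)\leq\max\{\dim B+1,l\}$. If $|B|$ is bounded, so are all $n_v$ in $Z(B)$.
\item For a subcomplex $B'\subseteq B$ we have $Z(B')\subseteq Z(B)$, compatibly with the cocycles, and $Z(B')\cap B=B'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal B$ be the infinite $\Delta$-complex whose $k$-simplices, for $k\leq d$, are the tuples $(x_0,\dots,x_k)$ in $\Z^l$ up to translation. It carries a tautological cocycle and an affine map to $T^l$. The cocycle $\lambda$ assigns such a tuple to every simplex of $B$. Sending the midpoint of the $i$-th and $j$-th vertices to $\lfloor(x_i+x_j)/2\rfloor$ defines a map from the edgewise subdivision of $B$ to $\mathcal B$. Call its image $B_1$, and repeat to obtain $B_2,\dots,B_b\subset\mathcal B$.

Each step halves the gaps up to an error of $\frac12$ in each coordinate. So every simplex of $B_i$ is a face of one whose gaps are, up to order and an error of at most $1$, the gaps of a simplex of $B$ divided by $2^i$. Consequently $|B_i|\leq C|B|$. Moreover, $B_b$ lies in the fixed finite subcomplex $\mathcal B'$ generated by the simplices with gaps of size at most $2$.

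Join disjoint copies of $B,B_1,\dots,B_b$ by prisms, gluing each top by the rounding map. The cocycle extends if we place each cone point at the first vertex of its simplex. Finally, triangulate once and for all the mapping cylinder of a simplicial approximation of $\mathcal B'\to T^l$, and extend the tautological cocycle over it. Attach $T^l$ together with the part of this cylinder lying over $B_b$. The three properties follow from the construction.
\end{proof}

Applying this lemma directly to the boundary $A$ of a tube would cost $|A|\log(1/\ell)$, which is too much. Polynomial growth lets us turn the product into a sum.

\begin{prop}\label{prop:circle}
Given $D\geq1$, put $\theta=1/(2D)$. There is $C=C(D)$ with the following property. Let $A$ be a finite connected simplicial complex of degree at most $D$, and let $\xi$ be an integral $1$-cocycle on $A$ with $|\xi|\leq2^b$, $b\geq1$. Suppose that in the $\Z$-cover defined by $\xi$, each ball of radius $\rho\geq2$ in the $1$-skeleton has at most $\rho^D$ vertices. Then $A$ is a subcomplex of a complex $Z$ with
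\[
\dim Z\leq C,\qquad\|Z\|_\theta\leq C(|A|+b),
\]
and there is a homotopy equivalence $Z\to S^1$ inducing $[\xi]$ on $A$. If $\xi=0$, one can instead take $Z$ contractible.
\end{prop}

\begin{proof}
\emph{Step 1: partitions.} Let $J\geq1$ be minimal with $2^J\geq|A|$. We construct partitions $\mathcal Q_J,\dots,\mathcal Q_1$ of the vertex set, each refining the one before, by the ball-growing method of \cite{Awe}. The partition $\mathcal Q_J$ has one block. Write $A[Q]$ for the full subcomplex on $Q$.

Let $\rho=2^j$. In a block of $\mathcal Q_{j+1}$, take concentric balls of the induced graph. For some $i<\rho$ their numbers of vertices satisfy
\[
\#B(i+1)/\#B(i)\leq\rho^{D/\rho}\leq1+Cj2^{-j}.
\]
Make $B(i)$ a block of $\mathcal Q_j$, delete it, and continue in the remaining graph. This cuts at most $Cj2^{-j}|A|$ new edges in total. Each $A[Q]$ with $Q\in\mathcal Q_j$ has a rooted spanning tree of depth less than $2^j$.

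Let $\partial_j$ be the subcomplex generated by the simplices lying in no block of $\mathcal Q_j$, and put $\partial Q=\partial_j\cap A[Q]$. Then
\begin{equation}\label{eq:cut}
A=:\partial_0\supseteq\partial_1\supseteq\dots\supseteq\partial_J=\emptyset,\qquad|\partial_j|+\#\mathcal Q_j\leq Cj2^{-j}|A|\quad(j\geq1).
\end{equation}
Here we used that $A$ is connected, so $\#\mathcal Q_j\leq|\partial_j|+1$.

\emph{Step 2: local lattices.} Let $Q\in\mathcal Q_j$ and $\rho=2^j$. A \emph{relation} is an integral $1$-cycle in $A[Q]$ of $\ell^1$-norm at most $R_j=C_18^j$ on which $\xi$ vanishes; $C_1\geq1$ is fixed below. Let $L_Q$ be the group of $1$-cycles of $A[Q]$ modulo relations and torsion.

Closing up an edge through the spanning tree gives a \emph{basic loop} of length at most $2\rho$. Assigning to each edge the class of its basic loop defines an $L_Q$-valued cocycle $\lambda_Q$, since boundaries of triangles are relations. The cocycle $\xi$ induces $\psi_Q:L_Q\to\Z$, and $\psi_Q\lambda_Q$ is cohomologous to $\xi$ on $A[Q]$. For $Q\subseteq Q'\in\mathcal Q_{j+1}$, inclusion induces $\chi:L_Q\to L_{Q'}$ with $\psi_{Q'}\chi=\psi_Q$.

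We claim that $L_Q$ has bounded rank and a basis in which $|\lambda_Q|\leq2^{Cj^2}$. Moreover, each basis vector is a rational combination of boundedly many basic loops, with coefficients in $[0,1]$.

By hypothesis, $\xi$ takes at most $R^D$ values on loops at the root of length at most $R$. Let $F$ be a maximal set of basic loops whose subset sums have distinct $\xi$-values, and let $k=\#F$. We may assume $k\geq1$, since otherwise $L_Q=0$. From $2^k\leq(2\rho k)^D$ we get $k\leq Cj$. Choose $C_1$ so that $2\rho^2(k+1)\leq R_j$.

By maximality, every basic loop differs by a relation from a $\{0,\pm1\}$-combination of $F$. Substituting these combinations into the relations shows that $L_Q$ is a quotient of $\Z^F$, with kernel rationally spanned by vectors of the kernel of $\ell^1$-norm at most $kR_j$.

Let $l$ be the rank of $L_Q$ and let $f_1,\dots,f_l\in F$ be independent in $L_Q$. Their combinations with coefficients in $\{0,\dots,\rho-1\}$ have distinct $\xi$-values, since otherwise a difference would be a relation. So $\rho^l\leq(2\rho^2k)^D$, and $l$ is bounded.

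The index $I$ of $\langle f_1,\dots,f_l\rangle$ in $L_Q$ is at most a nonzero $(k-l)\times(k-l)$ minor formed from the kernel vectors above. Thus $I\leq(kR_j)^k\leq2^{Cj^2}$. Choose the $f_i$ to maximize $I$. By Cramer's rule, every element of $F$ has coordinates in $[-1,1]$ with respect to the $f_i$. The Hermite normal form gives a basis of $L_Q$ with coordinates in $[0,1]$. Its determinant is $1/I$, so the inverse matrix has entries at most $CI$. This proves the claim.

In these bases, $\chi$ has entries at most $2^{Cj^2}$, and $\psi_Q$ has entries at most $C2^{j+b}$. On $A[Q]$, the difference $\lambda_{Q'}-\chi\lambda_Q$ is the coboundary of a $0$-cochain $\beta$ with $|\beta|\leq2^{Cj^2}$, obtained by summing $\lambda_{Q'}$ along the tree of $Q$.

\emph{Step 3: construction.} For $Q\in\mathcal Q_j$, let $Z_Q$ denote the construction of Lemma \ref{lem:torus} for $\lambda_Q$, with parameter $C_2j^2$ in place of $b$. Here $C_2$ is large, and $d$ is the maximum of $D+1$ and the bound on the ranks. Put $A_0=A$ and
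\[
A_j=\partial_j\cup\bigcup_{Q\in\mathcal Q_j}Z_Q(\partial Q)\qquad(j\geq1).
\]
These complexes have dimension at most $d$. For $Q'\in\mathcal Q_{j+1}$, let $B_{Q'}\subseteq A_j$ be the union of $\partial_j\cap A[Q']$ and the $Z_Q(\partial Q)$ with $Q\subseteq Q'$. The $B_{Q'}$ are disjoint, cover $A_j$ together with $\partial_{j+1}$, and meet $\partial_{j+1}$ in $\partial Q'$.

Extend $\lambda_{Q'}$ over $Z_Q(\partial Q)$ as $\chi\lambda_Q$ plus the coboundary of $\beta$, where $\beta=0$ on new vertices. By Step 2 and Lemma \ref{lem:torus}(1), its size is at most $2^{C(j+1)^2}$ with $C$ independent of $C_2$. So we may form
\[
E_j=\partial_{j+1}\cup\bigcup_{Q'\in\mathcal Q_{j+1}}Z_{Q'}(B_{Q'})\ \supseteq\ A_j\cup A_{j+1}.
\]
The inclusion $Z_{Q'}(\partial Q')\subseteq Z_{Q'}(B_{Q'})$ is a homotopy equivalence, since both retract to the same torus. Hence $E_j$ strongly deformation retracts to $A_{j+1}$. It follows that
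\[
Z'=E_0\cup_{A_1}E_1\cup_{A_2}\dots\cup_{A_{J-1}}E_{J-1}
\]
contains $A$ and deformation retracts to $A_J$, which is a single torus. If $\xi=0$, all $L_Q$ vanish and $Z'$ is contractible.

We extend $\xi$ over $Z'$ inductively, keeping it cohomologous to $\psi_Q\lambda_Q$ on each $A[Q]\cup Z_Q(\partial Q)$. If this holds at level $j$, then $\xi-\psi_{Q'}\lambda_{Q'}$ is a coboundary on these complexes and on $A[Q']$. The intersections $A[Q]$ are connected, so it is a coboundary on $A[Q']\cup B_{Q'}$. Extending a primitive arbitrarily extends $\xi$ over $Z_{Q'}(B_{Q'})$ as required.

On the torus $A_J$, the class of $\xi$ is thus represented by a cocycle of size at most $C2^{J+b}$. Apply Lemma \ref{lem:torus} once more to this cocycle, with $l=1$, and attach the result to $Z'$. This gives $Z\simeq S^1$, and the equivalence induces $[\xi]$ on $A$.

\emph{Step 4: size.} By \eqref{eq:cut} and Lemma \ref{lem:torus}(2),
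\[
|E_j|\leq C(j+1)^52^{-j}|A|.
\]
Each of the disjoint pieces $Z_{Q'}(B_{Q'})$ has at most $C(j+1)^42^{Dj}$ simplices, and this also bounds the $n_v$ in $E_j$. Therefore $\|E_j\|_\theta\leq C(j+1)^92^{-j/2}|A|$. Minkowski's inequality in $\ell^{1+\theta}$ gives $\|Z'\|_\theta\leq C|A|$. The last cylinder has bounded degree and size at most $C(J+b)$.
\end{proof}

\subsection{Constructing the cover}
For every stratum $Y$, including $X$, choose a maximal $\delta$-separated subset of $(Y\cap X_0)/\Gamma_Y$ and lift it to $Y$. Make these choices equivariantly in $Y$, and let $P$ be the union of the lifts. Then $P\cap Y$ is $\delta$-dense in $Y\cap X_0$. By Lemma \ref{lem:strata}(2), a ball of radius $\mu/4$ meets boundedly many orbits in $P$. So Theorem \ref{thm:count} gives
\begin{equation}\label{eq:P}
\sum_{p\in P/\Gamma}\omega(p)\leq C\V.
\end{equation}

For $p\in P$, let $Y_p$ be the smallest stratum containing $p$, and set
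\[
r_p=r+4\kappa\codim Y_p\in[r,\tfrac32r],\qquad B_p=B(p,r_p).
\]
Let $G_p$ be the finite abelian group generated by the elliptic elements of $\Theta_{r_p}(p)$. Since $G_{\gamma p}=G_p$ for $\gamma\in G_p$, the sets $[p]=G_pp$ partition $P$ into \emph{classes}. Our covering sets are the unions $G_pB_p$, one for each class.

The group $G_p$ commutes with $\Theta_\mu(p)$. Hence each of the following sets is a union of classes, where $Y$ is a stratum, $F\subseteq\Theta$, and $\alpha$ is a short axis:
\begin{gather*}
P(Y,F)=\{p\in P\cap Y:F\subseteq\Theta_\eps(p)\},\qquad P_\alpha=\{p\in P:\phi_\alpha(p)<\eps\},\\
P_+=\{p\in P:\phi_\alpha(p)\geq\eps/2\text{ for all short }\alpha\},\qquad W_\alpha=P_\alpha\cap P_+.
\end{gather*}

\begin{lem}\label{lem:bounded}
A ball of radius $\mu/4$ meets boundedly many classes in $P_+$.
\end{lem}

\begin{proof}
It meets boundedly many orbits. For $p\in P_+$ the set $\Theta_{r_p}(p)$ has no hyperbolic element, so it generates $G_p$. Apply Lemma \ref{lem:strata}(3).
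\end{proof}

The union $U=\bigcup_pB_p$ contains $X_0$. The next lemma shows that it is stable under the flow out of the cusps. It plays the role of the stretched balls of \cite{Sen}.

\begin{lem}\label{lem:cusp}
A geodesic coming from a parabolic fixed point $z$, once it has entered $U$, stays in $U$ until it leaves $\Omega_z$. Consequently $U$ is $\Gamma$-homotopy equivalent to $X$, and $U\cap\Omega_z$ is $\Gamma_z$-homotopy equivalent to $X$.
\end{lem}

\begin{proof}
Suppose the geodesic first exits $U$ at $y\in\Omega_z$, leaving a ball $B_p$. Then $\eps\leq\phi_z(p)<\mu$, so $r_p=r$. Let $b$ be the Busemann function increasing away from $z$. Its derivative along $[p,y]$ is nonnegative at $y$, and hence at least $-r$ at $p$ by \eqref{eq:hess}.

Move $p$ away from $z$ by $r^2$, obtaining $p'$. The Hessian of $d(\cdot,y)$ is at most $3/r$ along the way, so $d(p',y)\leq r+3r^3$. By Lemma \ref{lem:flow}, $\phi_z(p')\geq\eps+100r^3$. The point of $[p',y]$ at distance $50r^3$ from $p'$ therefore lies in $X_0$. So some point of $P$ lies within $r-47r^3+\delta<r$ of $y$, which contradicts $y\notin U$.

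Flowing along the geodesics now retracts both $U$ and $X$ onto $X_+$. It also retracts both $U\cap\Omega_z$ and $X$ onto $\{\phi_z=3\eps/2\}$.
\end{proof}

\subsection{Nerve construction}
Let $\cN$ be the nerve of the balls $B_p$, and $\hN$ the nerve of the sets $G_pB_p$. By Lemmas \ref{lem:nerve} and \ref{lem:cusp}, $\cN$ is a model for $\Gamma$. The map $q:\cN\to\hN$, $p\mapsto[p]$, is simplicial and surjective on simplices, and $\hN$ has finite stabilizers. For a union of classes $V$, write $\cN(V)$ and $\hN(V)$ for the full subcomplexes on $V$. A displacement function varies by at most $6r$ on the vertices of a simplex of $\cN$.

\begin{lem}\label{lem:retract}
Let $Y'\subsetneq Y$ be strata, and let $V$ be a nonempty union of sets $P(Y,F)$ with $Y\cap Y(F)=Y'$. Then $\cN(V)$ and $\hN(V)$ strongly deformation retract onto $\cN(P\cap Y')$ and $\hN(P\cap Y')$, respectively. The retractions are equivariant under the common stabilizer of $V$ and $Y'$.
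\end{lem}

\begin{proof}
We have $P\cap Y'\subseteq V$ by the definition of $\Theta$. Let $h$ be the height over $Y'$. For $v\in V$, the stratum $Y'$ is defined by a subset of $\Theta_\mu(v)$. So it is invariant under $\Theta_\mu(v)$, and $h$ is constant on classes. Also, the pairs $(v,Y')$ lie in finitely many $\Gamma$-orbits, so $h$ takes finitely many values on $V$. It suffices to retract the subcomplex on $V\cap\{h\leq t\}$ onto the one on $V\cap\{h<t\}$, for each value $t>0$.

Let $h(v)=t$. The elements defining $Y_v$ preserve $Y'$, so their displacement does not increase along the segment from $v$ to $Y'$. Thus this segment lies in $Y_v$. We define a finite nonempty set $D(v)\subseteq P$.

If $t\leq\kappa$, let $D(v)$ consist of the points of $P\cap Y_v\cap Y'$ within $\delta$ of the foot point of $v$. For such a point $w$ we have $\codim Y_w>\codim Y_v$, so $r_w\geq r_v+4\kappa\geq r_v+2d(v,w)$.

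If $t>\kappa$, let $D(v)$ consist of the points of $P\cap Y_v$ within $\delta$ of the point $v'$ of Lemma \ref{lem:flow}. Here $r_w\geq r_v$.

In both cases every $w\in D(v)$ satisfies
\[
w\in V,\qquad h(w)<t,\qquad G_v\subseteq G_w,\qquad B_v\cap\{h\leq t\}\subseteq B_w.
\]
This follows from the triangle inequality in the first case and from Lemma \ref{lem:flow} in the second.

Let $\sigma$ be a simplex of $\cN$ on $V\cap\{h\leq t\}$. Projecting a common point of its balls to the convex set $\{h\leq t\}$ gives a common point of height at most $t$. Hence $\sigma$, together with all $D(v)$ for its vertices $v$ of height $t$, spans a simplex. Moving each such $v$ linearly to the barycentre of $D(v)$ is the required retraction.

For $\hN$, move $[v]$ to the barycentre of $q(D(v))$. This is well defined: for $\gamma\in G_v$ we have $D(\gamma v)=\gamma D(v)$, and $[\gamma w]=[w]$ because $G_v\subseteq G_w$.
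\end{proof}

\begin{prop}\label{prop:model}
The complex $\hN$ is a model for $\Gamma$.
\end{prop}

\begin{proof}
We show by induction on $\dim Y$ that $q:\cN(P\cap Y)\to\hN(P\cap Y)$ is a $\Gamma_Y$-homotopy equivalence for every stratum $Y$. The case $Y=X$ is the assertion.

Let $V_0$ be the set of $p\in P\cap Y$ such that $G_p$ fixes $Y$ pointwise. Classes in $V_0$ are single points, so $q$ is an isomorphism on $\cN(V)$ for every $V\subseteq V_0$. Suppose a simplex has a vertex $p\notin V_0$. Some elliptic $\gamma\in\Theta_{r_p}(p)$ acts nontrivially on $Y$, and since $r_p+6r<\eps$, all vertices of the simplex lie in $P(Y,\{\gamma\})$.

So both complexes are covered by the full subcomplexes on $V_0$ and on the sets $P(Y,\{\gamma\})$, for elliptic $\gamma\in\Theta$ acting nontrivially on $Y$. On intersections involving $V_0$, the map $q$ is an isomorphism. Any other nonempty intersection is spanned by a set $P(Y,F)$ for which $Y\cap Y(F)$ is a smaller stratum. There $q$ is an equivariant equivalence by Lemma \ref{lem:retract} and induction. Lemma \ref{lem:nerve}(2) completes the proof.
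\end{proof}

Put $K=\hN/\Gamma$ and $K_+=\hN(P_+)/\Gamma$. For a short axis $\alpha$, put $K_\alpha=\hN(P_\alpha)/\Gamma_\alpha$ and $A_\alpha=\hN(W_\alpha)/\Gamma_\alpha$. Since $\eps/2+6r<\eps$, the complex $K$ is obtained from $K_+$ by attaching the $K_\alpha$ along the disjoint subcomplexes $A_\alpha$, one for each orbit of short axes.

Modulo $G_p$, every simplex at $[p]$ is represented by points within $3r$ of $p$. So by Lemma \ref{lem:bounded} and \eqref{eq:P}, $K_+$ has bounded degree and at most $C\V$ vertices. The $K_\alpha$ need not have bounded degree, and we replace them using the next lemma.

\begin{lem}\label{lem:tube}
The complex $K_\alpha$ is homotopy equivalent to $\alpha/\Gamma_\alpha$, a circle or an interval. Let $\xi$ represent the restriction to $A_\alpha$ of a generator of $H^1(K_\alpha;\Z)$, with $\xi=0$ in the interval case. Then $\xi$ can be chosen so that $(A_\alpha,\xi)$ satisfies the hypotheses of Proposition \ref{prop:circle} with bounded $D$ and $b\leq C\log(1/\ell(\alpha))$.
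\end{lem}

\begin{proof}
Let $h$ be the height over $\alpha$ and $\Gamma^0$ the pointwise stabilizer of $\alpha$. We have $G_p\subseteq\Gamma^0$ for $p\in P_\alpha$. By Lemma \ref{lem:retract}, $\hN(P_\alpha)$ retracts onto $\hN(P\cap\alpha)=\cN(P\cap\alpha)$. The union of the balls centred on $\alpha$ retracts onto $\alpha$, so this nerve is a model for $\Gamma_\alpha$. This proves the first claim.

In the circle case the relevant cover of $A_\alpha$ is $\widetilde A=\hN(W_\alpha)/\Gamma^0$. Extend the arc length coordinate of the projection to $\alpha$ affinely over simplices, divide by $\ell(\alpha)$, and take integer parts at the vertices. The coboundary of this function descends to $\xi$, and $|\xi|\leq2/\ell(\alpha)$.

\emph{Connectedness.} Where $\phi_\alpha\geq\eps/2$ we have $h\geq\eps/8$. There, by Lemma \ref{lem:flow}(2), $\phi_\alpha$ increases by at least $3\delta$ on each outward normal segment of length $s$. The set
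\[
O=\{\eps/2+2\delta<\phi_\alpha<\eps-2\delta\}
\]
is an interval bundle over the unit normal bundle of $\alpha$, so it is connected. Each point of $O$ is within $\delta$ of $W_\alpha$, and each point of $W_\alpha$ is within $s$ of $O$. The balls $B_p$ with $p\in W_\alpha$ thus cover $O$ and all meet $O$. So $A_\alpha$ is connected.

\emph{Growth.} It suffices to bound balls in $\widetilde A$, since in the interval case $A_\alpha$ is a quotient of $\widetilde A$. By Lemma \ref{lem:bounded} we may ignore the subdivisions. An edge path of length at most $\rho$ then lifts, modulo $\Gamma^0$, to a sequence $p_0,p_1,\dots$ in $W_\alpha$ with steps of length less than $1$.

Let $y$ be a lowest point of this sequence and $x$ any point of it. Let $x'$ be the projection of $x$ to height $h(y)$, and put $t=a^{-1}\log\rho+C$. If $h(y)\geq t$, then by (R1) the projection of the broken geodesic to height $h(y)-t$ has length at most $1$. So $d(x',y)\leq2t+1$. If $h(y)<t$, the same inequality holds for some $\Gamma_\alpha$-translate of $x'$.

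Choose a hyperbolic $g\in\Gamma_\alpha$ with $d_g(x)<\eps$. Since $\phi_\alpha(y)\geq\eps/2$, Lemma \ref{lem:dir} and (R1) give
\[
c_1e^{-n(2t+1)}\leq d_g(x')\leq Ce^{-a(h(x)-h(y))}.
\]
Hence $h(x)-h(y)\leq Ct$. In the first case the sequence stays within $Ct$ of $p_0$. In the second it stays within $Ct$ of the segment of $\alpha$ of length $2\rho$ centred at the foot point of $p_0$. Both regions are covered by $\rho^C$ balls of radius $\mu/4$, and Lemma \ref{lem:bounded} finishes the proof.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
For $n\geq2$ and $0<a\leq1$ there are $C=C(n,a)$ and $D=D(n,a)$ such that $(M_+,\partial M_+)$ is homotopy equivalent to a $(D,C\cdot\V(M))$-simplicial pair. In particular, $M$ is homotopy equivalent to a $(D,C\cdot\V(M))$-simplicial complex.
\end{thm}

\begin{proof}
For $n=2$, the space $M_+$ is a compact surface. The Gauss--Bonnet theorem bounds its genus, its number of boundary components and the number of cusps by $C\Vol(M)$, and it bounds $\Vol(M)$ from below. The claim follows, so let $n\geq3$.

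For a parabolic fixed point $z$, let $\mathcal L_z$ be the nerve of the convex sets $B_p\cap\{d_g<2\eps\}$, where $p\in P$ and $g\in\Gamma_z$ is parabolic. These sets cover $U\cap\Omega_z$. So $\mathcal L_z$ is a model for $\Gamma_z$, by Lemmas \ref{lem:nerve} and \ref{lem:cusp}. Each $p$ that occurs has $\Theta_\mu(p)=\emptyset$, and so occurs with boundedly many $g$ by Lemma \ref{lem:strata}(3). Thus $(p,g)\mapsto[p]$ induces a simplicial map with bounded fibres
\[
K'=\bigsqcup_z\mathcal L_z/\Gamma_z\longrightarrow K_+\subseteq K,
\]
where $z$ runs over the cusps, and $K'$ has bounded degree. Attach the simplicial mapping cylinder of this map to $K$.

The spaces $X_+$ and $\partial\Omega_z$ are equivariantly homotopy equivalent to $X$, for $\Gamma$ and $\Gamma_z$ respectively. By Proposition \ref{prop:model} and the uniqueness of maps into models, $K'\to K$ corresponds up to homotopy to the cofibration $\partial M_+\hookrightarrow M_+$. So the enlarged complex and its subcomplex $K'$ form a pair homotopy equivalent to $(M_+,\partial M_+)$.

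For each orbit of short axes, Lemma \ref{lem:tube} and Proposition \ref{prop:circle} give a complex $Z_\alpha\supseteq A_\alpha$. There is a homotopy equivalence $Z_\alpha\to K_\alpha$ whose restriction to $A_\alpha$ is homotopic to the inclusion. The two complexes are therefore homotopy equivalent relative to $A_\alpha$. Replace every $K_\alpha$ by $Z_\alpha$. The resulting complex $K''$ has bounded dimension and, by Corollary \ref{cor:short},
\[
\|K''\|_\theta\leq C|K_+|+C\sum_\alpha\Bigl(|A_\alpha|+\log\frac1{\ell(\alpha)}\Bigr)\leq C\V,
\]
where $\theta>0$ depends only on $n$ and $a$. Apply Lemma \ref{lem:degree} to $(K'',K')$.
\end{proof}

\section{Applications}\label{sec:app}

The torsion bound follows from the model by the usual determinant estimate, as in \cite{BaGS}.

\begin{thm}\label{thm:tors}
There is $C=C(n,a)$ such that $\log|\tors H_k(M;\Z)|\leq C\cdot\V(M)$ for all $k$.
\end{thm}

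\begin{proof}
Let $S$ be the complex from Theorem \ref{thm:main}. The order of $\tors H_k(S;\Z)$ divides every nonzero minor of maximal size of the boundary matrix $\partial_{k+1}$. The columns of this matrix have norm $\sqrt{k+2}$. By Hadamard's inequality the order is at most $(D+2)^{|S|/2}$.
\end{proof}

\begin{cor}\label{cor:gel}
For every symmetric space $S$ of non-compact type there are $C$ and $D$ with the following property. Every irreducible finite-volume $S$-manifold $M$, assumed arithmetic if $\dim S=3$, is homotopy equivalent to a $(D,C\cdot\Vol(M))$-simplicial complex.
\end{cor}

\begin{proof}
Arithmetic manifolds are covered by \cite[Theorem 1.5(1)]{Gel} and \cite{FHR}. For a non-arithmetic manifold, $S$ has rank one by Margulis's arithmeticity theorem, and $\dim S\neq3$. After rescaling, Theorem \ref{thm:main} applies with $a=\frac12$.
\end{proof}

For group homology we use the full weight $\omega$ in \eqref{eq:P}.

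\begin{thm}\label{thm:group}
For $n\geq4$ and every $k$ there is $C=C(n,a,k)$ such that $\log|\tors H_k(\Gamma;\Z)|\leq C\cdot\Vol(M)$.
\end{thm}

\begin{proof}
Consider the spectral sequence of the action on the barycentric subdivision of $\hN$ \cite[VII.7]{Bro}, which converges to $H_*(\Gamma;\Z)$. Its term $E^2_{ij}$ is the Bredon homology of $\hN$ with coefficients $\sigma\mapsto H_j(\Gamma_\sigma;\Z)$. We have $E^2_{i0}=H_i(M;\Z)$, and the terms with $j\geq1$ are finite. Hence
\[
|\tors H_k(\Gamma;\Z)|\leq|\tors H_k(M;\Z)|\cdot\prod_{j=1}^k|E^2_{k-j,j}|.
\]
By Theorem \ref{thm:tors}, it remains to show $\log|E^2_{ij}|\leq C(j)\Vol(M)$ for $j\geq1$.

A finite group $H<O(n)$ has an abelian normal subgroup of rank at most $n$ and bounded index. So $H_j(H;\Z)$ has at most $C(j)$ generators, by the Hochschild--Serre spectral sequence. It is killed by $|H|$, and thus
\begin{equation}\label{eq:finite}
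\log|H_j(H;\Z)|\leq C(j)\log|H|.
\end{equation}

Filter $\hN$ by the dimension of the smallest stratum containing the vertices of a simplex. Bredon homology is equivariantly homotopy invariant and has long exact sequences and excision. So $|E^2_{ij}|$ is at most the product, over the orbits of strata $Y$, of the orders of the corresponding $\Gamma_Y$-homology groups of the pairs $(\hN(P\cap Y),\mathcal S_Y)$. Here
\[
\mathcal S_Y=\bigcup_\gamma\hN(P\cap Y\cap\Min(\gamma))\ \subseteq\ \mathcal T_Y=\bigcup_\gamma\hN(P(Y,\{\gamma\})),
\]
and $\gamma$ runs over the elements of $\Theta$ with $Y\not\subseteq\Min(\gamma)$. This inclusion is a $\Gamma_Y$-homotopy equivalence by Lemmas \ref{lem:retract} and \ref{lem:nerve}(2). So we may replace $\mathcal S_Y$ by $\mathcal T_Y$.

If $Y$ is a short axis, then $\mathcal T_Y=\emptyset$ and $\hN(P\cap Y)$ is equivariantly equivalent to the line $Y$. This line has a cell structure with at most three orbits of cells, whose stabilizers have order at most $2N(p)$ for any $p\in P\cap Y$.

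Otherwise, let $\sigma$ be a simplex of $\hN(P\cap Y)$ outside $\mathcal T_Y$, and let $[p]$ be one of its vertices. Then $p\in P_+$ and $G_p$ fixes $Y$, since otherwise $\sigma$ would lie in $\mathcal T_Y$ as in the proof of Proposition \ref{prop:model}. So the vertices of $\sigma$ are single points within $3r$ of $p$, and the stabilizer of $\sigma$ has order at most $N(p)$. By Lemmas \ref{lem:strata}(2) and \ref{lem:bounded}, each $p$ occurs for boundedly many pairs $(Y,\sigma)$.

Bounding each homology group by its chain group, and using \eqref{eq:finite} and \eqref{eq:P}, we conclude that
\[
\log|E^2_{ij}|\leq C(j)\sum_{p\in P/\Gamma}\omega(p)\leq C(j)\Vol(M).\qedhere
\]
\end{proof}

\end{document}
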